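# Statistical Properties of Weakly Coupled Lattices of Viana Maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider infinite lattices of Viana maps (quadratic maps forced by an expanding map of the circle) interacting through an arbitrary $C^2$-small coupling of finite range. We prove that the lattice has a unique regular invariant measure, that this measure is physical, and that its correlations decay at a stretched exponential rate in time and in space. All estimates are uniform in the size of the system. This extends the theory of space-time chaos from uniformly hyperbolic local maps to local maps with recurrent critical points.

## 1. Introduction and statement of our result

Coupled map lattices are basic models of spatially extended chaos, and in numerical work the local map is usually quadratic [Ka]. Their central mathematical problem goes back to Bunimovich and Sinai [BS]. One wants to show that chaos survives weak coupling in infinite volume, in the sense that there is a unique natural invariant measure and that it mixes in time and in space.

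This problem has been solved for smooth expanding or uniformly hyperbolic local maps (see e.g. [BS, PS, BK, JP]), and by Keller and Liverani [KL1, KL2] for piecewise expanding ones. Beyond uniform hyperbolicity, there are results on finite-dimensional coupled systems [TY] and on mean field limits of intermittent maps [BaK]. To our knowledge the problem has remained open for every lattice of smooth maps with recurrent critical points.

The natural maps to start from are those of Viana [V], whose non-uniform expansion is robust in spite of the critical points. A single Viana map has a unique absolutely continuous invariant measure [A, AV], with stretched exponential decay of correlations [BG, G]. Its other equilibrium states have been studied recently [DL, L].

In this paper we solve the problem for lattices of Viana maps. Our starting point is the work of De Simoi, Fernando and Fleming-Vázquez [DFF] on mostly expanding fast-slow maps of the two-torus. They thicken standard pairs into absolutely continuous *standard patches*. The regularity of a patch may deteriorate, but it is recovered on average, and this allows patches to be coupled repeatedly in total variation. We show that this scheme can be run with critical points and in arbitrarily many dimensions.

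### 1.1. A first version of the main result

Let $h(x)=a-x^2$, where $a\in(1,2)$ is such that $0$ is strictly preperiodic and $h$ is topologically mixing on $[h^2(0),h(0)]$. Fix compact intervals $I\subset\operatorname{int}I^+$ and $I^+\subset(-2,2)$ with $h(I^+)\subset \operatorname{int} I$. Let $\mathbb T=\mathbb R/\mathbb Z$ and
$$Y=\mathbb T\times\mathbb R,\qquad M=\mathbb T\times I,\qquad M^+=\mathbb T\times I^+ .$$
Fix an integer $q\ge16$ and a sufficiently small $\alpha>0$. The *Viana map* is
$$F(\theta,x)=\big(q\theta,\ a+\alpha\sin2\pi\theta-x^2\big),$$
and it sends $M^+$ into the interior of $M$.

Fix integers $d,r\ge1$ and let $\mathbb L\subset\mathbb Z^d$ be finite or infinite. A *coupling of strength $\varepsilon$ on $\mathbb L$* is a map of $Y^{\mathbb L}$ of the form
$$\Phi(z)_i=z_i+g_i(z).$$
Here $g_i$ is an $\mathbb R^2$-valued $C^2$ function of the coordinates $z_j$ with $|j-i|\le r$, and its partial derivatives of order $0$, $1$ and $2$ are bounded by $\varepsilon$. Let $F_{\mathbb L}$ apply $F$ at each site of $\mathbb L$. We study
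$$T=\Phi\circ F_{\mathbb L}:M^{\mathbb L}\to M^{\mathbb L}.$$

**Main Theorem.** *Let $\mathbb L=\mathbb Z^d$ and let $\varepsilon$ be small enough. Then $T$ has an invariant probability measure $\nu$, with absolutely continuous finite-dimensional marginals, that describes the time averages of almost every point for the product of the normalized Lebesgue measures. The correlations of local Lipschitz observables at time lag $n$ and distance $\Delta$ are $O(\exp(-c(n+\Delta)^{1/4}))$ for some $c>0$.*

### 1.2. A more precise statement

Absolute continuity of the marginals does not single out an invariant measure, even for expanding local maps [JJ]. Uniqueness must therefore be stated within a class.

Write $\|\cdot\|$ for the total variation norm, $\mu_A$ for the marginal of $\mu$ on $A\subset\mathbb L$, and $\tau_{i,w}$ for translation of the $i$-th coordinate by $w\in\mathbb R^2$. For $\beta\in(0,1]$ put $\omega_\beta(t)=\exp(-\beta\sqrt{\log^+(1/t)})$.

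**Definition 1.1.** A signed measure $\mu$ on $M^{\mathbb L}$ is *$(K,\kappa,\beta)$-regular* if $\|\mu\|\le K$ and
$$\|\tau_{i,w}\mu_A-\mu_A\|\le K|A|^\kappa\,\omega_\beta(|w|)$$
for all finite $A\subset\mathbb L$, $i\in A$ and $w\in\mathbb R^2$. It is *regular* if this holds for some $K,\kappa\ge0$ and $\beta\in(0,1]$.

Regular measures have absolutely continuous finite-dimensional marginals. The class contains Lebesgue measure and, more generally, all measures of bounded variation in the sense of [KL1].

**Theorem 1.2.** *There is $\varepsilon_0>0$, depending only on $F,d,r$, with the following property. For every $\mathbb L\subset\mathbb Z^d$ and every coupling of strength $\varepsilon\le\varepsilon_0$, the map $T$ has a unique regular invariant probability measure $\nu$. Moreover:*

*(a) If $\mu$ is a regular probability measure, then for every finite $A\subset \mathbb L$ and $n\ge0$,*
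$$\|(T_*^n\mu)_A-\nu_A\|\le C|A|^Ce^{-cn^{1/4}}.$$

*(b) Let $\varphi$ be a bounded measurable function of the sites in a finite set $A$, and $\psi$ a Lipschitz function of the sites in a finite set $A'$. Then*
$$|\nu(\psi\cdot\varphi\circ T^n)-\nu(\psi)\nu(\varphi)|\le C(|A|+|A'|)^C\|\psi\|_{\rm Lip}\|\varphi\|_\infty\, e^{-c(n+\operatorname{dist}(A,A'))^{1/4}}.$$

*(c) If $\mu$ is a regular probability measure, then $\frac1n\sum_{j<n}\delta_{T^jz}\to\nu$ weakly for $\mu$-almost every $z$.*

*(d) If $\mathbb L$ is finite, $\nu$ is the only absolutely continuous invariant probability measure, and all its Lyapunov exponents are at least $c$.*

*The constants $C,c>0$ depend only on $F,d,r$ and, in (a), on the regularity constants of $\mu$.*

### 1.3. Remarks on the assumptions

The coupling may act on both variables and need not be translation invariant. In particular $T$ need not be a skew product. The usual diffusive coupling of the variables $x_i$ is included, after a cutoff outside $M^+$. The forcing amplitude $\alpha$ is fixed before $\varepsilon$, so we claim nothing about unforced quadratic maps.

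We use two published facts about a single map.

**(V1)** (Viana [V, §2].) There are $C,c_0>0$ with the following property. Let $X:[0,1)\to I^+$ be $C^2$ with $|X'|,|X''|\le\alpha$, and let $x_j$ be the second coordinate of $F^j(\theta,X(\theta))$. Then for all $n\geq1$,
$$\operatorname{Leb}\Big\{\theta:\prod_{j=1}^n|2x_j|<e^{c_0n}\Big\}\le Ce^{-c_0\sqrt n}.$$
This is the main estimate in Viana's proof. Its constants do not depend on the admissible curve $X$.

**(V2)** ([A, AV]; see [G, Theorem 1.1 and §1.2].) The map $F:M\to M$ has a unique absolutely continuous invariant probability measure $\nu_F$. This measure is mixing, and its basin has full Lebesgue measure in $M$.

### 1.4. Remarks on the result

The closest earlier theorem is that of [KL1]. It rests on a Lasota–Yorke inequality in bounded variation and gives exponential rates. No such inequality holds here, since $F$ maps smooth densities to unbounded ones that are not of bounded variation.

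From [DFF] we take the scheme of evolving patches, waiting until a random regularity function is small, cancelling the common mass, and starting again. Two obstacles are new.

First, a tangent vector can move from site to site and visit the critical set at each of them. We must therefore control the contraction along all space-time paths at once.

Second, our regularity function has only a stretched exponential tail, so we have no geometric drift condition as in [DFF]. We replace it by an induction on scales, in which the distance between two patches is squared at each step.

Several tools come from elsewhere. Our standard pairs are a lattice version of Viana's admissible curves [V] and Dolgopyat's standard pairs [D]. Changing a measure one site at a time is as in [KL1]. The coarse graining in Section 4 is in the spirit of [CGGK], and integration by parts with a cutoff is a standard device of Malliavin calculus. A squaring argument for stochastic Ising models appears in [AH].

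### 1.5. Outline

Section 2 bounds the inverse derivative by a sum over paths. Section 3 introduces pairs and patches. Section 4 proves a large deviation estimate for paths, and Section 5 deduces that patches recover their regularity. Section 6 contains the coupling argument and the proof of Theorem 1.2. Section 7 lists some remaining questions.

### 1.6. Conventions

The symbol $C_\#$ stands for positive constants that depend only on $F,d,r$. Throughout, $\varepsilon$ is smaller than a threshold depending on the same data. We write $S\mu$ for the push-forward $S_*\mu$.

On $\mathbb Z^d$ we use the maximum norm, and $Q(p,L)=\{i:|i-p|\le L\}$. On $\mathbb R^2$ and on products over sites we use the $\ell^1$ norm. Lipschitz constants refer to this norm, and $\|\psi\|_{\rm Lip}$ includes $\|\psi\|_\infty$.

For a matrix $P$ indexed by sites, $\|P\|$ is the largest row or column sum of the norms of its entries, and $|P|_1$ is the sum of the norms of all entries. The norm $\|\cdot\|$ is submultiplicative, and
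$$|PP'|_1,\ |P'P|_1\le\|P\|\,|P'|_1,\qquad \big|\partial\log|\det P|\big|\le2\|P^{-1}\|\,|\partial P|_1 .$$
For a map $G$ defined on $\mathbb R^\Lambda$ we put $[G]=\sup\max_k|\partial_kDG|_1$.

## 2. Hyperbolicity

### 2.1. The local map and the coupling

Let $\zeta(\theta,x)=-\log|2x|$. On $M^+$ we have $\zeta\ge-\log4$ and
$$|\det DF|=qe^{-\zeta},\qquad |DF^{-1}|\le\max\Big\{\frac{|2x|+2\pi\alpha}{q|2x|},\frac1{|2x|}\Big\}=e^{\zeta}.\tag{2.1}$$

Let $B\ge1$ be a constant, to be fixed in Section 4.

**Lemma 2.1.** *If $\varepsilon$ is small enough in terms of $B$, every coupling on a finite set $\Lambda$ is a diffeomorphism of $Y^\Lambda$. It satisfies*
$$|(D\Phi^{-1})_{ij}|\le e^{1/B-B|i-j|},$$
*and $\log|\det D\Phi|$ is $C_\#$-Lipschitz.*

*Proof.* Since $\|Dg\|\le C_\#\varepsilon$, the map $\Phi$ is a diffeomorphism. In the norm $\sum_ie^{B|i-j|}|v_i|$, the operator $Dg$ has norm at most $C_\#e^{Br}\varepsilon$. The Neumann series then gives the bound on the entries. Finally, each coordinate affects only a bounded number of entries of $D\Phi$, which gives the last claim. ∎

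### 2.2. Schedules and paths

The induction in Section 6 requires systems in which some sites stop evolving.

**Definition 2.2.** A *schedule* is a sequence of finite sets $\Lambda_0\supset\Lambda_1\supset\cdots$ together with a coupling $\Phi_t$ of strength $\varepsilon$ on each $\Lambda_t$. It defines maps $S_t=\Phi_t\circ F_{\Lambda_t}$ of $Y^{\Lambda_0}$, which fix the coordinates outside $\Lambda_t$. The sites of $\Lambda_t$ are *active* at time $t$.

For $z\in(M^+)^{\Lambda_0}$ write $z_t=S_{t-1}\cdots S_0z$, with coordinates $z_{i,t}=(\theta_{i,t},x_{i,t})$, and put $\zeta_{i,t}=\zeta(z_{i,t})$. If $i\in\Lambda_t$, then $z_{i,t+1}\in M$. Also, $z_{i,t}$ depends only on the initial coordinates in $Q(i,tr)$.

A *path on $[s,n)$* is a sequence $\pi=(i_s,\dots,i_{n-1})$ with $i_t\in\Lambda_t$. With $l=n-s$, we set
$$|\pi|=\sum_t|i_{t+1}-i_t|,\qquad\zeta(\pi)=\sum_t\zeta_{i_t,t},\qquad \mathfrak w(\pi)=e^{\zeta(\pi)+l/B-B|\pi|}.$$

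Let $Z_n$ be a unit vector supported at a site of $\Lambda_{n-1}$. Away from the critical set, define $Z_t=DS_t(z_t)^{-1}Z_{t+1}$ for $t<n$. Then $Z_t$ is supported in $\Lambda_t$. By (2.1) and Lemma 2.1, its component at a site $j$ satisfies
$$|Z_s(j)|\le\sum_{\pi\text{ on }[s,n),\ i_s=j}\mathfrak w(\pi).\tag{2.2}$$

## 3. Standard pairs and standard patches

### 3.1. Standard pairs: definitions

**Definition 3.1.** Let $\Lambda$ be finite and $K\ge1$. A *$K$-pair* on $\Lambda$ consists of

- a $C^2$ map $X:\mathbb R^\Lambda\to(I^+)^\Lambda$ with $\|DX\|\le\alpha$ and $[X]\le\alpha$;
- a positive probability density $\rho$ on $\mathbb R^\Lambda$ such that $\log\rho$ is $K$-Lipschitz.

We identify the pair with the image of $\rho\,d\theta$ under $\theta\mapsto(\theta\bmod1,X(\theta))$. A *$K$-family* is a finite measure that is an integral of $K$-pairs against a positive measure. Pairs and families with $K=1$ are called *standard*.

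Working on $\mathbb R^\Lambda$ spares us from ever cutting a pair. For a $K$-pair on one site we have $|\rho'|\le K\rho$, and hence
$$\sum_{m\in\mathbb Z}\ \sup_{[m,m+1]}\rho\le1+K.\tag{3.1}$$

### 3.2. Standard pairs: dynamics

**Proposition 3.2.** *Let $\mu$ be a $K$-family on $\Lambda$ and let $S=\Phi\circ F_\Lambda$. Then:*

*(a) every marginal of $\mu$ is a $K$-family;*

*(b) if $f>0$ and $\log f$ is $K'$-Lipschitz, then $f\mu$ is a $(K+2K')$-family;*

*(c) $S\mu$ is a $\max\{1,K/e\}$-family;*

*(d) $S\mu(|x_i|\le\delta)\le C_\#K\sqrt\delta\,\|\mu\|$ for all $i\in\Lambda$ and $\delta>0$.*

*Proof.* It suffices to treat a single pair. For (a), condition on the angles of the discarded sites. For (b), note that $\theta\mapsto(\theta,X(\theta))$ is $2$-Lipschitz.

To prove (c), lift the angles and write $S(\theta,X(\theta))=(G(\theta),H(\theta))$. Put $H_j^0=a+\alpha\sin2\pi\theta_j-X_j^2$. Since $|X_j|\le2$,
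$$\|DH^0\|\le(2\pi+4)\alpha,\qquad[H^0]\le(4\pi^2+2\alpha+4)\alpha .$$
The maps $G-q\theta$ and $H-H^0$ are the components of $g(q\theta,H^0)$. As $g$ has finite range, the chain rule bounds both $\|D\,\cdot\|$ and $[\,\cdot\,]$ of these maps by $C_\#\varepsilon$.

Thus $G$ is a diffeomorphism of $\mathbb R^\Lambda$ with $\|DG^{-1}\|\le1/15$. The image of the pair is given by $\tilde X=H\circ G^{-1}$ and $\tilde\rho=(\rho/|\det DG|)\circ G^{-1}$. We have
$$\|D\tilde X\|\le\frac{\|DH\|}{15}\le\alpha,\qquad[\tilde X]\le\frac{[H]}{15^{2}}+\frac{\|DH\|\,[G]}{15^{3}}\le\alpha .$$
The Lipschitz constant of $\log\tilde\rho$ is at most $(K+C_\#\varepsilon)/15\le K/e$. This proves (c).

For (d) we follow [V]. Fix all angles except $\theta_i$, and regard $H_i$ as a function of $\theta_i$. Then
$$|H_i'-2\pi\alpha\cos2\pi\theta_i|\le4\alpha+C_\#\varepsilon,\qquad|H_i''+4\pi^2\alpha\sin2\pi\theta_i|\le6\alpha+C_\#\varepsilon .$$
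So $|H_i'|\ge\alpha/3$ on the intervals where $|\cos2\pi\theta_i|\ge2^{-1/2}$, and $|H_i''|\ge\alpha$ on the remaining intervals. Hence $\{|H_i|\le\delta\}$ meets each unit interval in a set of length at most $C_\#\sqrt\delta$. Now apply (3.1) to the conditional density of $\theta_i$. ∎

### 3.3. Standard patches

Fix a $C^1$ probability density $b$ on $\mathbb R$ that is positive exactly on $(-1,1)$. For $u\ge1$ define a probability density on $\mathbb R^2$ by
$$\gamma_u(\theta,x)=\tfrac12e^{2u}\exp(-e^u|\theta|)\,b(e^ux).$$
It satisfies $\int|w|\gamma_u(w)\,dw\le C_\#e^{-u}$ and $\int|\nabla\gamma_u|\le C_\#e^u$.

Let $N_P^u$ be the Markov operator that adds independent random vectors with density $\gamma_u$ to the coordinates in $P$. For any finite signed measure $\mu$,
$$\|N_P^u\mu-\mu\|\le\sum_{i\in P}\int\|\tau_{i,w}\mu-\mu\|\,\gamma_u(w)\,dw.\tag{3.2}$$
If $z$ and $z'$ agree outside $P$, then
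$$\|N_P^u(\delta_z-\delta_{z'})\|\le C_\#e^u|z-z'|.\tag{3.3}$$

Choose $u_*\ge1$ such that the $e^{-u_*}$-neighbourhood of $I$ lies in $I^+$.

**Definition 3.3.** For $z\in M^\Lambda$ and $u\ge u_*$, the *standard patch* of centre $z$ and *depth* $u$ is $\mu_z^u=N^u_\Lambda\delta_z$.

A patch is absolutely continuous. It is also an $e^u$-family, made of pairs with constant $X$.

Fix a schedule and let the initial point be distributed according to a patch of depth $u$. We write $\mathbb P$ and $\mathbb E$ for probability and expectation, and $\mu_t$ for the law of $z_t$. By Proposition 3.2, the marginal of $\mu_t$ on $\Lambda_t$ is a standard family for $t\ge u$. Moreover, for $i\in\Lambda_t$ and $R\ge0$,
$$\mathbb P(\zeta_{i,t}>R)\le\begin{cases}C_\#e^{u-R/2}&\text{for all }t\ge0,\\ C_\#e^{-R/2}&\text{for }t\ge u+1.\end{cases}\tag{3.4}$$
For $t=0$ this follows from the bound $C_\#e^u$ on the density of $x_{i,0}$.

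## 4. Large deviations along paths

**Proposition 4.1.** *There are $\chi\in(0,1)$ and $B_0>0$ with the following property. Let $n>s\ge u+1$, $l=n-s$ and $R\ge1$. Outside an event of probability at most $C_\#|\Lambda_0|(l+R)e^{-R}$, every path on $[s,n)$ satisfies*
$$\zeta_{i_s,s}+\zeta(\pi)\le-\chi l+B_0|\pi|+C_\#R^2 .$$

*Proof.* Let $\bar\zeta=\min\{\zeta,k_0\}$, where the integer $k_0$ is chosen in Step 2. Let $n_k(\pi)$ be the number of times $t$ with $\zeta_{i_t,t}>k$. Then
$$\zeta(\pi)\le\sum_t\bar\zeta(z_{i_t,t})+\sum_{k\ge k_0}n_k(\pi).$$

**Step 1: very deep returns.** By (3.4), outside an event of probability $C_\#|\Lambda_0|le^{-R}$, we have $\zeta_{i,t}\le2R$ for all $t\in[s,n)$ and $i\in\Lambda_t$. Then $\zeta_{i_s,s}\le2R$, and $n_k(\pi)=0$ for $k\ge2R$.

**Step 2: deep returns.** Fix a large integer $k$. Cut $[s,n)$ into $J=\lceil l/k^2\rceil$ consecutive blocks of length $k^2$, the last one possibly shorter.

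A *tube* is a sequence $y=(y_1,\dots,y_J)$ in $\mathbb Z^d$ such that $y_1=\lfloor i/k^4\rfloor$, coordinatewise, for some $i\in\Lambda_0$. Put $|y|=\sum_j|y_{j+1}-y_j|$. For $t$ in the $j$-th block, the *section* of the tube at time $t$ is $\Lambda_t\cap Q(k^4y_j,2k^4)$. Let $\mathcal N(y)$ count the times $t$ at which the section contains a site with $\zeta_{i,t}>k$. We claim that
$$\mathbb E\,e^{\mathcal N(y)/12}\le e^{l/k^2}.\tag{4.1}$$

Choose a $2e^k$-Lipschitz function $\xi:\mathbb R\to[0,1]$ that equals $1$ for $|x|\le e^{-k}/2$ and vanishes for $|x|\ge e^{-k}$. Put
$$f_t=1+e^{k/4}\sum_i\xi(x_{i,t}),$$
where the sum runs over the section at time $t$.

Suppose that a measure on trajectories has a standard family as its active marginal at time $t-1$. By Proposition 3.2(d), weighting it by $f_t$ multiplies its mass by at most $1+C_\#k^{4d}e^{-k/4}$. This is at most $e^{1/k^2}$ for large $k$. Since $\log f_t$ is $2e^{5k/4}$-Lipschitz, the weighted measure is an $e^{2k}$-family at time $t$. It is therefore standard again from time $t+2k$ on.

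By induction, $\mathbb E\prod_tf_t\le e^{l/k^2}$ when $t$ runs over one residue class modulo $3k$ in $[s,n)$. Let $\mathcal N_\iota$ be the part of $\mathcal N(y)$ that comes from the class $\iota$. Since $f_t\ge e^{k/4}$ at each time that is counted, we get $\mathbb Ee^{k\mathcal N_\iota/4}\le e^{l/k^2}$. The quantity $\mathcal N(y)/12$ is the average of the $3k$ numbers $k\mathcal N_\iota/4$, so (4.1) follows by convexity.

We have $\sum_ye^{-|y|}\le|\Lambda_0|e^{C_\#J}$. By Markov's inequality, outside an event of probability $|\Lambda_0|e^{-R}$, all tubes satisfy
$$\mathcal N(y)\le12\big(R+|y|+C_\#J+l/k^2\big).$$

Given a path $\pi$, let $y_j=\lfloor i_t/k^4\rfloor$, where $t$ is the first time of the $j$-th block. Then $|y|\le J+|\pi|/k^4$. The path stays in this tube except in blocks where it travels more than $k^4$, and these blocks contain at most $|\pi|/k^2$ times. Therefore
$$n_k(\pi)\le C_\#\big(R+(l+|\pi|)/k^2\big),$$
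with $C_\#$ independent of $k$.

We now fix $k_0$ large and sum over $k_0\le k<2R$. Together with Step 1, this shows that outside a further event of probability $2R|\Lambda_0|e^{-R}$,
$$\sum_{k\ge k_0}n_k(\pi)\le C_\#R^2+\tfrac18c_0(l+|\pi|)\quad\text{for all }\pi.\tag{4.2}$$

**Step 3: the truncated sum.** Let $\Psi=\frac1N\sum_{j<N}\bar\zeta\circ F^j$, a Lipschitz function on $M^+$. By (V1) and (3.1), every standard pair $\ell$ on one site satisfies
$$\ell(\Psi)\le\frac{k_0-c_0(N-1)}{N}+C_\#(k_0+c_0)e^{-c_0\sqrt{N-1}} .$$
Fix $N$ so large that the right-hand side is at most $-3c_0/4$. Then fix $\sigma>0$ so small that $\sigma\Psi$ is $\frac12$-Lipschitz and $\ell(e^{\sigma\Psi})\le e^{-5\sigma c_0/8}$ for all such $\ell$.

By Proposition 3.2(a)–(c), a standard family weighted by $e^{\sigma\Psi(z_i)}$ is standard again after one step. Hence, for each path,
$$\mathbb E\exp\Big(\sigma\sum_t\Psi(z_{i_t,t})\Big)\le e^{-5\sigma c_0l/8}.$$
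Choose $B_1$ such that $\sum_{v\in\mathbb Z^d}e^{-\sigma B_1|v|}\le e^{\sigma c_0/8}$. We apply Markov's inequality and sum over paths. Outside an event of probability $|\Lambda_0|e^{-R}$, we obtain
$$\sum_t\Psi(z_{i_t,t})\le-\tfrac12c_0l+B_1|\pi|+R/\sigma\quad\text{for all }\pi.\tag{4.3}$$

Finally, $\bar\zeta=\Psi+U-U\circ F$ for the Lipschitz function $U=\sum_{j<N}(1-\frac{j+1}N)\,\bar\zeta\circ F^j$. At an active site, $|U(Fz_{i,t})-U(z_{i,t+1})|\le C_\#\varepsilon$. The sum along a path therefore telescopes except at the jumps:
$$\sum_t\bar\zeta(z_{i_t,t})\le\sum_t\Psi(z_{i_t,t})+2\|U\|_\infty(1+|\pi|)+C_\#\varepsilon l .$$
Take $C_\#\varepsilon\le c_0/8$ and combine this with (4.2) and (4.3). The proposition follows with $\chi=\min\{c_0/4,1/2\}$. ∎

We now fix $B>B_0$ with $1/B\le\chi/8$ and $\sum_{v\in\mathbb Z^d}e^{-(B-B_0)|v|}\le e^{\chi/8}$. Summing over the paths on an interval of length $l$ then gives
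$$\sum_\pi e^{l/B-(B-B_0)|\pi|}\le|\Lambda_0|e^{\chi l/4}.\tag{4.4}$$

## 5. Regularity of patches

The image of a patch is an irregular measure. We now show that, apart from a small mass, it is regular at a scale that eventually becomes independent of the initial depth.

**Proposition 5.1.** *There is $C_1\ge1$ with the following property. Consider a schedule with $|\Lambda_0|\le V$ and a patch of depth $u$. For all $n\ge1$, $R\ge1$, $i\in\Lambda_{n-1}$ and $w\in\mathbb R^2$,*
$$\|\tau_{i,w}\mu_n-\mu_n\|\le C_\#V^2\big(e^{-R}+|w|W_*\big),$$
*where $W_*=e^{C_1R^2}+e^{C_1(u+R)^2-\chi n/4}$.*

*Proof.* The role of the Lyapunov function of [DFF] is played by
$$W=\sum_{s=0}^{n-1}\ \sum_{\pi\text{ on }[s,n)}\kappa_s\,e^{\zeta_{i_s,s}}\,\mathfrak w(\pi),$$
where $\kappa_0=e^u$ and $\kappa_s=1$ for $s>0$.

**Step 1: the tail of $W$.** Let $s_0=\lceil u\rceil+1$. For each $s$ with $s_0\le s<n$, apply Proposition 4.1 with $2R+l^{1/3}$ in place of $R$, where $l=n-s$. The exceptional probabilities add up to at most $C_\#Ve^{-R}$. Outside these events, paths on $[s,n)$ satisfy
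$$\zeta_{i_s,s}+\zeta(\pi)\le-\chi l/2+B_0|\pi|+C_\#R^2 .$$

By (3.4), at the cost of another $C_\#Ve^{-R}$, we may assume that $\zeta_{j,t}\le4(u+R)$ at all active sites for $t<s_0$. Consider a path starting at a time $s<s_0$, and split it at time $s_0$ if $n>s_0$. We get
$$\zeta_{i_s,s}+\zeta(\pi)\le-\chi n/2+B_0|\pi|+C_\#(u+R)^2 .$$

Summing these bounds by means of (4.4), and choosing $C_1$ large, we find
$$\mathbb P(W>VW_*)\le C_\#Ve^{-R}.\tag{5.1}$$

**Step 2: integration by parts.** Let $Z_n$ be one of the two coordinate vectors at site $i$, and define $Z_t$ as in Section 2.2. We regard $Z_t$ as a vector field in the variable $z_t$. By (2.2) and $e^\zeta\ge1/4$,
$$\sum_{t<n}\sum_{j\in\Lambda_t}e^{\zeta_{j,t}}|Z_t(j)|\le W,\qquad e^u|Z_0|\le4W.\tag{5.2}$$

The divergence transforms according to
$$\operatorname{div}Z_t=(\operatorname{div}Z_{t+1})\circ S_t-Z_t\cdot\nabla\log|\det DS_t|,$$
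and $\operatorname{div}Z_n=0$. Thus (2.1), Lemma 2.1 and (5.2) give $|\operatorname{div}Z_0|\le C_\#W$.

As a function of the variables $\zeta_{j,t}$, the function $\log W$ has partial derivatives in $[0,2]$. Also, $|Z_0\cdot\nabla\zeta_{j,t}|\le2e^{\zeta_{j,t}}|Z_t(j)|$. Hence $|Z_0\cdot\nabla\log W|\le4W$.

Define the cutoff
$$\eta=\max\big\{0,\ \min\{1,\ 1+\log(VW_*)-\log W\}\big\}.$$
It equals $1$ where $W\le VW_*$ and vanishes where $W\ge eVW_*$. In particular it vanishes near the critical set of $S_{n-1}\cdots S_0$, where $W$ tends to infinity.

Let $\rho$ be the density of the initial patch. The vector field $\eta\rho Z_0$ is Lipschitz and compactly supported, and the preceding bounds give
$$\int|\operatorname{div}(\eta\rho Z_0)|\le C_\#VW_*\Big(1+e^{-u}\sum_j\int|\nabla_j\rho|\Big)\le C_\#V^2W_* .$$

Let $\mu'$ be the image of $\eta\rho\,dz$ at time $n$. For a smooth bounded function $\varphi$,
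$$|\mu'(Z_n\cdot\nabla\varphi)|=\Big|\int\varphi(z_n)\operatorname{div}(\eta\rho Z_0)\,dz\Big|\le C_\#V^2W_*\|\varphi\|_\infty .$$
Hence $\|\tau_{i,w}\mu'-\mu'\|\le C_\#V^2W_*|w|$. By (5.1), $\|\mu_n-\mu'\|\le C_\#Ve^{-R}$, and the proposition follows. ∎

For $R\ge u_*$ we define a depth and a waiting time by
$$u(R)=(C_1+1)R^2,\qquad m(R)=\big\lceil4C_1(u(R)+R)^2/\chi\big\rceil\le C_\#R^4 .$$
Proposition 5.1 and (3.2) give the following.

**Corollary 5.2.** *Let $|\Lambda_0|\le V$, $n\ge1$ and $P\subset\Lambda_{n-1}$. The bound*
$$\|N_P^v\mu_n-\mu_n\|\le C_\#V^3e^{-R}$$
*holds in each of the following cases:*

*(a) the patch has depth $u$, $R\ge1$ and $v=C_1(u+R)^2+R$;*

*(b) the patch has depth $u(R')$, $u_*\le R\le R'$, $n\ge m(R')$ and $v=u(R)$.*

## 6. Coupling

Our main result follows from this estimate for finite systems.

**Theorem 6.1 (Coupling).** *There are $\varepsilon_0,c_1>0$ and $n_*\geq1$ with the following property. For every $n\ge n_*$ there is $R\ge\max\{u_*,c_1n^{1/4}\}$ such that*
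$$\|T^nN_\Lambda^{u(R)}f\|\le C_\#|\Lambda|^4e^{-R/2}\|f\|$$
*for every finite $\Lambda$, every coupling on $\Lambda$ of strength $\varepsilon\le\varepsilon_0$, and every finite signed measure $f$ on $M^\Lambda$ of total mass zero.*

We prove this theorem in Sections 6.1–6.3. First we deduce our main result from it.

*Proof of Theorem 1.2.* Let $f$ be a $(K,\kappa,\beta)$-regular signed measure of total mass zero. Given $A$ and $n\ge n_*$, let $\Lambda$ be the set of sites of $\mathbb L$ within distance $nr$ of $A$, so that $|\Lambda|\le|A|(2nr+1)^d$.

Replace the coordinates outside $\Lambda$ by constants in the functions $g_i$. This produces a finite system on $\Lambda$, and it does not change the coordinates in $A$ at time $n$. By (3.2) and $u(R)\ge R^2$,
$$\|N^{u(R)}_\Lambda f_\Lambda-f_\Lambda\|\le C_\#K|\Lambda|^{\kappa+1}e^{-\beta R/2}.$$
Theorem 6.1 now yields
$$\|(T^nf)_A\|\le CK|A|^{\kappa+4}e^{-cn^{1/4}},\tag{6.1}$$
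where $C$ and $c$ depend only on $\kappa,\beta,F,d,r$. After enlarging $C$, this holds for all $n\ge0$.

*Existence, uniqueness and (a).* Let $\mu^0$ be the product over $\mathbb L$ of a fixed one-site patch supported in $M$. It is regular. Proposition 5.1, applied to the finite system above, gives for $i\in A$, $n\ge1$ and $R\ge1$
$$\|\tau_{i,w}(T^n\mu^0)_A-(T^n\mu^0)_A\|\le C_\#|A|^2n^{2d}\big(e^{-R}+|w|e^{C_\#R^2}\big).\tag{6.2}$$
For small $w$, take $R$ to be a small multiple of $\sqrt{\log(1/|w|)}$. The case $n=1$ shows that $T\mu^0$ is regular.

We may thus apply (6.1) to $T\mu^0-\mu^0$. It shows that the finite-dimensional marginals of $T^n\mu^0$ converge in norm, at the rate stated in (a), to those of a probability measure $\nu$. This measure is invariant, because $\varphi\circ T$ depends on finitely many sites whenever $\varphi$ does.

Using (6.2) with the same $R$ and with $n=\lceil R^4\rceil$, we see that $\nu$ is regular, with constants depending only on $F,d,r$. Applying (6.1) to $\mu-\nu$ proves (a), and with it uniqueness.

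*Proof of (b).* The measure $(\psi-\nu(\psi))\nu$ has total mass zero. Its marginal on any finite set $A$ is obtained from $\nu_{A\cup A'}$. It is therefore regular, with the same $\kappa,\beta$ as $\nu$ and with $K\le C_\#|A'|^\kappa\|\psi\|_{\rm Lip}$. So (6.1) gives (b) when $\Delta=\operatorname{dist}(A,A')\le4rn$.

If $\Delta>4rn$, put $j=\lfloor\Delta/4r\rfloor\geq n$. The functions $\psi\circ T^j$ and $\varphi\circ T^{n+j}$ depend on disjoint sets of sites, so they are independent under $\mu^0$. Apply (a) to $\mu^0$ at time $j$, with the observables $\psi$, $\varphi\circ T^n$ and their product. This gives (b), since powers of $n\le j$ are absorbed by decreasing $c$.

*Proof of (c).* Let $\psi$ be a Lipschitz function of finitely many sites with $\nu(\psi)=0$. For $\sqrt N\le j\le j+n<N$, part (a) gives
$$\mu(\psi\circ T^j\cdot\psi\circ T^{j+n})=\nu(\psi\cdot\psi\circ T^n)+O\big(N^Ce^{-cN^{1/8}}\big).$$
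By (b), the sum $\sum_{\sqrt N\le j<N}\psi\circ T^j$ then has second moment $O(N)$ under $\mu$. The Borel–Cantelli lemma along squares, and the boundedness of $\psi$, give almost sure convergence of the Birkhoff averages to zero. Countably many Lipschitz functions of finitely many sites are dense among the continuous functions, so (c) follows.

*Proof of (d).* Uniqueness follows from (c) applied to Lebesgue measure. For the exponents, start from any patch and apply Proposition 4.1 with $s=\lceil u\rceil+1$ and $R=l^{1/3}$. The exceptional probabilities are summable in $l$. By (2.2) and (4.4), almost surely and for all large $l$,
$$|DT^l(z_s)^{-1}|\le C_\#|\mathbb L|\,e^{C_\#l^{2/3}-3\chi l/4}.$$
The sets on which patches have positive density form an open cover of $M^{\mathbb L}$, and $DT^s$ is invertible almost everywhere. Since $\nu$ is absolutely continuous, all its exponents are at least $3\chi/4$. ∎

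### 6.1. Proof of the Coupling Theorem: squaring

We measure the effect of changing one site by
$$\mathcal D_\varepsilon(n,u,V)=\sup\big\|S_{n-1}\cdots S_0(\mu_z^u-\mu_{z'}^u)\big\|\le2 .$$
The supremum is taken over all schedules of strength $\varepsilon$ with $|\Lambda_0|\le V$, all sites $p\in\Lambda_0$ such that
$$Q(p,nr)\cap\Lambda_0\subset\Lambda_{n-1},\tag{6.3}$$
and all $z,z'\in M^{\Lambda_0}$ that differ only at $p$. Condition (6.3) says that the sites which $p$ can influence stay active. We usually omit the subscript $\varepsilon$.

**Lemma 6.2.** *Consider a schedule with $|\Lambda_0|\le V$. Let $P\subset\Lambda_t$ satisfy $Q(p,nr)\cap\Lambda_t\subset\Lambda_{t+n-1}$ for all $p\in P$. Let $f$ be a finite signed measure on $Y^{\Lambda_0}$, carried by points whose coordinates in $\Lambda_t$ lie in $M$. Assume that the marginal of $f$ on $\Lambda_0\setminus P$ vanishes (if $P=\Lambda_0$, that $f$ has total mass zero). Then*
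$$\|S_{t+n-1}\cdots S_tN^u_{\Lambda_t}f\|\le V\,\mathcal D(n,u,V)\,\|f\| .$$

*Proof.* The positive and negative parts of $f$ have the same marginal outside $P$. Coupling them conditionally on these coordinates, we write $f$ as an integral of measures $\delta_z-\delta_{z'}$ against a measure of mass $\|f\|/2$, with $z=z'$ outside $P$.

Pass from $z$ to $z'$ one site at a time. This gives at most $V$ differences. After we apply $N^u_{\Lambda_t}$, each is a difference of two patches on $\Lambda_t$ whose centres differ at one site of $P$, times a common Dirac mass on the inactive sites. The definition of $\mathcal D$, applied to the schedule started at time $t$, bounds each term. ∎

**Lemma 6.3.** *If $u_*\le R\le R'$, $t\ge m(R')$ and $n\ge1$, then*
$$\mathcal D(t+n,u(R'),V)\le V\,\mathcal D(t,u(R'),V)\,\mathcal D(n,u(R),V)+C_\#V^3e^{-R}.$$

*Proof.* Take two patches as in the definition of the left-hand side, and let $f$ be the difference of their images at time $t$. Then $\|f\|\le\mathcal D(t,u(R'),V)$.

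The marginal of $f$ outside $P=Q(p,tr)\cap\Lambda_0$ vanishes. Condition (6.3) for $t+n$ shows that $P$ satisfies the hypothesis of Lemma 6.2. By Corollary 5.2(b), replacing $f$ by $N^{u(R)}_{\Lambda_t}f$ costs at most $C_\#V^3e^{-R}$. Now apply Lemma 6.2. ∎

Given $R_0\ge u_*$ and $n_0\ge1$, to be chosen below, set
$$R_{j+1}=\tfrac32R_j,\qquad n_{j+1}=2\big(m(R_{j+1})+n_j\big),\qquad\mathcal D_j(V)=\mathcal D(n_j,u(R_j),V).$$
Lemma 6.3, with $t=m(R_{j+1})$, $n=n_j$, $R=R_j$ and $R'=R_{j+1}$, gives
$$\mathcal D\big(n_{j+1}/2,u(R_{j+1}),V\big)\le2V\mathcal D_j(V)+C_\#V^3e^{-R_j}.$$
A second application, with $t=n=n_{j+1}/2$ and $R=R'=R_{j+1}$, gives
$$\mathcal D_{j+1}(V)\le C_2V^7\big(\mathcal D_j(V)^2+e^{-R_{j+1}}\big).\tag{6.4}$$
The constant $C_2$ is independent of $R_0$, $n_0$ and $\varepsilon$, and (6.4) also holds for $\varepsilon=0$.

### 6.2. Proof of the Coupling Theorem: localization

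To use (6.4) for large systems, we must show that distant sites hardly affect $\mathcal D$. Finite speed of propagation is not enough for this. The total variation norm sees the joint law of all sites, and $\Phi^{-1}$ has infinite range.

**Lemma 6.4.** *Let $n\ge1$, $u\ge u_*$, $R\ge1$ and $\lambda=\lceil C_1(u+R)^2+2R\rceil+2r$. For every $V$,*
$$\mathcal D(n,u,V)\le\mathcal D\big(n,u,(2n(r+\lambda)+1)^d\big)+C_\#nV^3e^{-R}.$$

*Proof.* Fix a schedule, a site $p$ and two patches as in the definition of $\mathcal D(n,u,V)$. For $0\le t\le n$ put $L_t=nr+(n-t)\lambda$.

Define an *inner schedule* as follows. Its active set is $\Lambda_t'=\Lambda_t\cap Q(p,L_t)$. Its coupling $\Phi_t'$ is obtained from $\Phi_t$ by keeping the functions $g_j$ with $j\in Q(p,L_t-r)$ and setting the others to zero. This schedule satisfies (6.3), and $|\Lambda_0'|\le(2L_0+1)^d$. Let $S_t'$ be its maps, extended by the identity to $Y^{\Lambda_0}$. Then
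$$S_t=O_t\circ S_t',\qquad O_t=\Phi_t\circ F_{\Lambda_t\setminus\Lambda_t'}\circ(\Phi_t')^{-1}.$$

The map $O_t$ changes only the coordinates in $E_t=\Lambda_t\setminus Q(p,L_t-r)$. Consider how these new coordinates depend on the coordinates in $Q(p,L_{t+1})$. They do so only through components of $(\Phi_t')^{-1}$ at sites outside $Q(p,L_t-2r)$. By Lemma 2.1, the corresponding partial derivatives are at most $C_\#e^{-\lambda}$.

Let $\tilde O_t$ change only the coordinates in $E_t$, and let it compute them as $O_t$ does, but with all arguments in $Q(p,L_{t+1})$ replaced by $(0,0)$. On $(M^+)^{\Lambda_0}$ we then have
$$|\tilde O_t-O_t|\le C_\#V^2e^{-\lambda}.$$

Put $v=C_1(u+R)^2+R$, and consider the Markov operator $\mathcal O_t=N^v_{E_t}\tilde O_t$. Let $\mu_t$ be the evolution of either patch under the original schedule. By (3.3) and Corollary 5.2(a),
$$\|\mathcal O_tS_t'\mu_t-\mu_{t+1}\|\le C_\#e^vV^2e^{-\lambda}+\|N^v_{E_t}\mu_{t+1}-\mu_{t+1}\|\le C_\#V^3e^{-R}.$$
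Markov operators do not increase the norm. Summing over $t$, we find that $\mu_n$ is within $C_\#nV^3e^{-R}$ of
$$(\mathcal O_{n-1}S_{n-1}')\cdots(\mathcal O_0S_0')\,\mu_0 .$$

The operator $\mathcal O_t$ involves only sites outside $Q(p,L_{t+1})$. For $\tau>t$, the map $S_\tau'$ involves only sites inside this cube. These operators therefore commute, and the last measure equals
$$(\mathcal O_{n-1}\cdots\mathcal O_0)(S_{n-1}'\cdots S_0')\,\mu_0 .$$
Take the difference for the two patches and discard the Markov operator $\mathcal O_{n-1}\cdots\mathcal O_0$. The sites outside $\Lambda_0'$ then form a common independent factor, and the lemma follows. ∎

### 6.3. Proof of the Coupling Theorem: conclusion

It remains to start the induction.

**Lemma 6.5.** *Let $u\ge u_*$. Then:*

*(a) $\mathcal D_0(n,u,1)\to0$ as $n\to\infty$, where the subscript means $\varepsilon=0$;*

*(b) for all $n$ and $V$, $\ \limsup_{\varepsilon\to0}\mathcal D_\varepsilon(n,u,V)\le\mathcal D_0(n,u,1)$.*

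*Proof.* (a) The map $z\mapsto\mu^u_z$ is norm continuous on the compact set $M$. It therefore suffices to show that $\mu_n=F^n\mu_z^u$ converges to $\nu_F$ in norm for each $z$.

For $n\ge1$ the measures $\mu_n$ are absolutely continuous and supported in $M$. By Proposition 5.1 and the Kolmogorov–Riesz theorem, they form a precompact subset of $L^1$. By (V2) their Cesàro averages converge to $\nu_F$ weakly, and hence in norm.

Let $G$ be the set where the density of $\nu_F$ is positive. Up to a Lebesgue null set, $G\subset F^{-1}G$. Thus $\mu_n(G)$ is non-decreasing, and it must tend to $1$. The restriction of $\mu_n$ to $G$ is absolutely continuous with respect to $\nu_F$. By mixing, its images converge weakly to $\mu_n(G)\nu_F$. Hence $\mu_n\to\nu_F$ weakly, and by precompactness also in norm.

(b) Fix $R\ge1$ and let $v=C_1(u+R)^2+R$. Both $S_t\mu_t$ and $F_{\Lambda_t}\mu_t$ are evolutions of a patch under a schedule, so Corollary 5.2(a) applies to both. Inserting $N^v_{\Lambda_t}$ and using (3.3), we obtain
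$$\|S_t\mu_t-F_{\Lambda_t}\mu_t\|\le C_\#(V^3e^{-R}+V\varepsilon e^v).$$
Summing over $t<n$ compares the schedule with its uncoupled version. In the uncoupled version the sites other than $p$ form a common independent factor, and $p$ stays active. Thus
$$\mathcal D_\varepsilon(n,u,V)\le\mathcal D_0(n,u,1)+C_\#n(V^3e^{-R}+V\varepsilon e^v).$$
Let $\varepsilon\to0$ and then $R\to\infty$. ∎

*Proof of Theorem 6.1.* We first treat a single uncoupled site. Choose $R_0\ge u_*$ such that $2C_2e^{-R}\le\frac12e^{-3R/4}$ for all $R\ge R_0$. By Lemma 6.5(a), choose $n_0$ such that the inequality
$$\mathcal D_{\varepsilon=0}(n_j,u(R_j),1)\le\tfrac12e^{-R_j/2}\tag{6.5}$$
holds for $j=0$. By (6.4) with $V=1$, it then holds for all $j$. Since $(3/2)^4>2$, the recursion for $n_j$ gives $n_j\le C_\#R_j^4$.

Now consider the coupled system. Lemma 6.4, with $n=n_j$, $u=u(R_j)$ and $R=R_j$, provides volumes $V_j\le C_\#R_j^{8d}$ such that
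$$\mathcal D_j(V)\le\mathcal D_j(V_j)+C_\#R_j^4V^3e^{-R_j}\quad\text{for all }V.\tag{6.6}$$

There is $j_0$, independent of $\varepsilon$, such that for $j\ge j_0$ the inequality
$$\mathcal D_j(V_j)\le e^{-R_j/2}\tag{6.7}$$
implies the same inequality for $j+1$. Indeed, for large $j$, (6.6) and (6.7) give $\mathcal D_j(V_{j+1})\le2e^{-R_j/2}$. Then (6.4) gives
$$\mathcal D_{j+1}(V_{j+1})\le C_\#R_j^{56d}e^{-R_j}\le e^{-3R_j/4}=e^{-R_{j+1}/2}.$$

By (6.5) and Lemma 6.5(b), there is $\varepsilon_0>0$ such that (6.7) holds for $j=j_0$ whenever $\varepsilon\le\varepsilon_0$. Hence it holds for all $j\ge j_0$. By (6.6),
$$\mathcal D_j(V)\le C_\#V^3e^{-R_j/2}\quad\text{for all }V\text{ and all }j\ge j_0 .$$

Given $n\ge n_*:=n_{j_0}$, choose $j$ with $n_j\le n<n_{j+1}$ and put $R=R_j$. Then $R\ge c_1n^{1/4}$ for a suitable $c_1>0$. Apply Lemma 6.2 to the constant schedule on $\Lambda$, with $t=0$ and $P=\Lambda$, for $n_j$ steps. The remaining $n-n_j$ steps do not increase the norm, and the theorem follows. ∎

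## 7. Conclusions

We do not claim that the exponent $1/4$ is optimal; for a single map, [G] gives $1/2$. The loss arises in Step 1 of Proposition 5.1. A patch of depth $u$ needs about $u$ steps to become a standard family, and we allow it a return of depth comparable to $u$ at each of these steps. A finer analysis of this transient might improve the rate.

The coupling argument of Sections 6.1–6.3 uses the local map only through Proposition 5.1 and (V2). It may therefore be useful for other local maps for which a similar regularity estimate can be proved.

Lattices of unforced quadratic maps remain open. Our proof uses the forcing twice, for the domination in Proposition 3.2(c) and for the non-flatness in Proposition 3.2(d). Without it, both would have to come from the neighbouring sites.
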